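\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Nalg}{N^{\mathrm{alg}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\begin{document}

\title[Linear growth of Reeb chords]{Linear growth of Reeb chords in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every contact form on a closed three-manifold and every Legendrian link, the number of Reeb chords of length at most $T$ is at least $cT$ for some $c>0$ and all large $T$. No genericity is assumed, and the linear rate is optimal. This strengthens the chord theorem of Hutchings and Taubes, and gives a sharp quantitative answer to a question of Colin, Hryniewicz and Rechtman. The proof uses neither holomorphic curves nor gauge theory. It rests on a G\aa rding inequality for the helicity of divergence-free vector fields tangent to the contact structure.
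\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Throughout the article $Y$ is a closed three-manifold with a smooth contact form $\alpha$, oriented by $\alpha\wedge d\alpha$. We write $R$ for the Reeb vector field and $\varphi_t$ for its flow, and $\Lambda\subset Y$ is a non-empty oriented Legendrian link. A \emph{Reeb chord} of length $\ell>0$ is a pair $(q,\ell)$ such that both $q$ and $\varphi_\ell(q)$ belong to $\Lambda$. The number of chords of length at most $T$, which may be infinite, is denoted by $N(T)$. Our main result is the following.

\begin{thm}\label{thm: main}
For every $(Y,\alpha)$ and every $\Lambda$ there is a constant $c>0$ such that
$$N(T)\ge cT$$
for all sufficiently large $T$.
\end{thm}

The rate cannot be improved. On the ellipsoid $\pi|z_1|^2/a+\pi|z_2|^2/b=1$ in $\C^2$, with $a/b$ irrational, the Reeb flow rotates the two coordinates with periods $a$ and $b$. The real points form a Legendrian knot, all of whose chords start on a coordinate axis, and $N(T)=2\lfloor 2T/a\rfloor+2\lfloor 2T/b\rfloor$.

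We will in fact bound from below a count in which chords of equal length are allowed to cancel. Suppose that $N(T)$ is finite for every $T$, since otherwise Theorem \ref{thm: main} is trivial. For $\ell>0$ let $m(\ell)$ be the algebraic intersection number of $\Lambda$ with the annuli swept out by $\varphi_t(\Lambda)$ for $|t-\ell|\le\epsilon$, where $\epsilon$ is small, and set
$$\Nalg(T)=\sum_{0<\ell\le T}|m(\ell)|.$$

\begin{thm}\label{thm: algebraic}
If $N(T)$ is finite for every $T$, then there is a constant $c>0$ such that $N(T)\ge\Nalg(T)\ge cT$ for all sufficiently large $T$.
\end{thm}

The existence of one chord was conjectured by Arnold \cite{Arnold} for the standard contact three-sphere. It was proved in that case by Mohnke \cite{Mohnke}, and for all closed contact three-manifolds by Hutchings and Taubes \cite{HT1,HT2}, who used embedded contact homology and Seiberg--Witten theory. For recent progress in higher dimensions see \cite{BC,Shelukhin}. The closest result to ours is due to Colin, Hryniewicz and Rechtman \cite{CHR}. They proved that every Legendrian knot has infinitely many chords if the Reeb flow has a Birkhoff section, which is the case for a generic contact form, and they asked whether there are always infinitely many. Exponential growth is known under topological hypotheses which make Legendrian contact homology large; see \cite{Alves,ACH}. We know of no earlier growth estimate which is valid for all contact forms and all Legendrian knots.

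Our argument is independent of these results, and its strategy is as follows. The link $\Lambda$ is a closed current tangent to $\ker\alpha$, and the Reeb flow acts on such currents preserving the linking form. The linking number of $\Lambda$ with $\varphi_t(\Lambda)$ can change only when $t$ crosses the length of a chord. The main observation is that, on currents tangent to $\ker\alpha$, the linking form is negative definite up to an error which is compact once the derivative along $R$ is controlled. This puts us close to the setting of Pontryagin's theory of Hermitian forms of finite index \cite{Pontryagin}. We show that a vector of positive square has a recurrence property: on average, its pairing with its translates stays away from zero. We then show that the translates of $\Lambda$ span a vector of positive square. Otherwise they would span a space on which the form vanishes, and this forces a linear relation among them which is impossible because they are essentially disjoint.

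Several ingredients come from elsewhere. The linking form is the helicity of fluid dynamics \cite{AK}, and its restriction to the currents we consider is the quadratic form of the middle operator in Rumin's complex \cite{Rumin}. Expressing a count of chords through the resolvent of the flow acting on currents, and relating it to linking numbers, is an idea that Dang and Rivi\`ere \cite{DR} used for geodesic flows of negatively curved surfaces. Section \ref{sec: recurrence} is modelled on the theory of definitisable operators of Krein and Langer \cite{Langer}, with entire functions in place of polynomials, and on the use of approximate eigenvectors of definite sign in \cite{LMM}.

We record two consequences.
\begin{cor}\label{cor: main}
\leavevmode
\begin{enumerate}
\item If $\Lambda$ meets no closed Reeb orbit, then for large $T$ it has at least $cT$ chords of length at most $T$ with pairwise distinct images.
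\item If $\Lambda$ is null-homologous and $N(T)$ is finite for every $T$, then for large $T$ the total variation of $t\mapsto\operatorname{lk}(\Lambda,\varphi_t(\Lambda))$ on $(0,T]$ is at least $cT$.
\end{enumerate}
\end{cor}

The plan of the article is the following. Sections \ref{sec: forms} and \ref{sec: recurrence} contain the functional analysis: in the first we introduce almost negative forms, and in the second we prove the recurrence of their positive vectors. In Section \ref{sec: helicity} we show that the helicity is almost negative. In Section \ref{sec: chords} we compute it on the translates of $\Lambda$ in terms of chords. The results stated above are proved in Section \ref{sec: proofs}.

\section{Almost negative invariant forms}\label{sec: forms}
This section and the next one involve no geometry. Let $H$ be a complex Hilbert space and let $U_t$, $t\in\R$, be a strongly continuous group of operators with $\|U_t\|\le e^{\omega|t|}$. We denote by $Z$ its generator, and by $D$ the domain of $Z$ with the norm $\|y\|_D^2=\|y\|^2+\|Zy\|^2$. We have $|\re\langle Zy,y\rangle|\le\omega\|y\|^2$, and $z-Z$ is invertible when $|\re z|>\omega$. We put $\kappa=\omega+1$. Sesquilinear forms are linear in the first variable, and $C$ is a constant which may change from line to line.

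\begin{dfn}\label{dfn: almost negative}
A sesquilinear form $Q\colon D\times H\to\C$ is \emph{almost negative} if the following conditions hold, where $Q(y)=Q(y,y)$.
\begin{itemize}
\item[(A1)] $|Q(y,v)|\le C\|y\|_D\|v\|$, and the restriction of $Q$ to $D\times D$ is Hermitian and invariant under $U_t$.
\item[(A2)] There are bounded operators $B,B'$ from $D$ to some Hilbert space such that $Q(y)=-\|y\|^2+\langle B'y,By\rangle$.
\item[(A3)] For $r\ge1$, a subspace of $D$ on which $\|y\|_D\le r\|By\|$ has dimension at most $Cr^3$.
\end{itemize}
\end{dfn}

We fix an almost negative form $Q$. Condition (A2) gives the G\aa rding inequality
\begin{equation}\label{eq: Garding}
\|y\|^2+Q(y)\le C\|y\|_D\|By\|.
\end{equation}
Condition (A3), applied to the spectral subspaces of $B^*B$, shows that $B$ is compact. Differentiating the invariance we obtain
\begin{equation}\label{eq: skew}
Q(Zy,y')+Q(y,Zy')=0
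\end{equation}
for $y,y'$ in the domain of $Z^2$. By density, $\re Q(y,Zy)=0$ for all $y\in D$.

\begin{lemma}\label{lemma: dimension}
There is a constant $C_0\ge 1$ with the following property. Let $K\ge1$ and let $E\subset D$ be a finite dimensional subspace on which $Q(y)\ge-\frac12\|y\|^2$. Then $\dim E\le C_0K^6$ in each of the following cases:
\begin{enumerate}
\item $\|y\|_D\le K\|y\|$ for all $y\in E$;
\item there is an endomorphism $M$ of $E$, with eigenvalues of modulus at most $K$, such that $\|Zy-My\|\le\|y\|$ for all $y\in E$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first case \eqref{eq: Garding} gives $\|y\|_D\le CK^2\|By\|$ on $E$, and we apply (A3).

In the second case let $n=\dim E$. We have $\|M+M^*\|\le2\kappa$. In an orthonormal basis in which $M$ is upper triangular, the entries of $M$ above the diagonal agree with those of $M+M^*$. Hence the square of the Hilbert--Schmidt norm of $M$ is at most $n(K^2+4\kappa^2)$, and at least $n/2$ singular values of $M$ are bounded by $CK$. The first case applies, with $CK$ in place of $K$, to the span of the corresponding singular vectors.
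\end{proof}

Let $\Sigma_+$ be the set of eigenvalues of $Z$ with positive real part, and let $\Sigma_0$ be the set of eigenvalues on the imaginary axis which have an eigenvector $y$ with $Q(y)\ge0$.

\begin{lemma}\label{lemma: spectrum}
The resolvent $(z-Z)^{-1}\colon H\to D$ is meromorphic on $\{\re z>0\}$, with poles at $\Sigma_+$. For $K\ge1$, the disc $\{|z|\le K\}$ contains at most $C_0K^6$ of these poles, counted with their orders, and at most $C_0K^6$ points of $\Sigma_0$.
\end{lemma}
\begin{proof}
Let $\re z>0$, $y\in D$ and $w=(z-Z)y$. Then $(\re z)\,Q(y)=\re Q(y,w)$, so that $|Q(y)|\le C\|y\|_D\|w\|$ with a constant depending on $z$. Together with \eqref{eq: Garding} and $\|y\|_D\le C(\|y\|+\|w\|)$, this gives
$$\|y\|_D\le C\big(\|(z-Z)y\|+\|By\|\big).$$
Since $B$ is compact, $z-Z\colon D\to H$ has closed range and finite dimensional kernel. The index of such operators is locally constant \cite[Section IV.5]{Kato}, and $z-Z$ is invertible for $\re z>\omega$. The analytic Fredholm theorem then shows that the resolvent is meromorphic. Each pole is an eigenvalue of finite algebraic multiplicity, and this multiplicity bounds the order of the pole.

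If $y$ is a sum of generalised eigenvectors for eigenvalues in $\Sigma_+$, then $U_ty\to0$ in $D$ as $t\to-\infty$, and therefore $Q(y)=0$. Eigenvectors for distinct imaginary eigenvalues are $Q$-orthogonal by invariance. Hence, if we choose an eigenvector with $Q\ge0$ for each point of $\Sigma_0$, then $Q\ge0$ on their span. Both bounds now follow from Lemma \ref{lemma: dimension}(2).
\end{proof}

We will use the following functional calculus. Let $\mathcal E$ be the algebra of entire functions which decay faster than every power of $|z|$ in each vertical strip. By Fourier inversion and a shift of the contour, its elements are the functions $g(z)=\int_\R\rho(t)e^{zt}\,dt$ where $\rho$ is smooth and all its derivatives decay faster than every exponential. We call $\rho$ the \emph{kernel} of $g$ and define
$$g(Z)=\int_\R\rho(t)U_t\,dt.$$

\begin{lemma}\label{lemma: neutral}
Let $V\subset D$ be a linear subspace which is invariant under $U_t$ and on which $Q$ vanishes. Then there is a non-zero $g\in\mathcal E$ such that $g(Z)V=0$.
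\end{lemma}
\begin{proof}
We restrict the group to the closure $\overline V$ of $V$ in $H$. A dense invariant subspace of the domain of a generator is a core \cite[Proposition II.1.7]{EN}, so $Q$ vanishes on $D\cap\overline V$. Let $S=(\kappa-Z)^{-1}|_{\overline V}$ and $0<s\le1$. If $\|Sw\|\ge s\|w\|$ on a subspace, then $\|y\|_D\le Cs^{-1}\|y\|$ on its image under $S$, and its dimension is at most $Cs^{-6}$ by Lemma \ref{lemma: dimension}(1). Thus $S$ is compact, its $n$-th singular value is $O(n^{-1/6})$, and $S$ belongs to the Schatten class of exponent $7$.

We recall Carleman's inequality \cite[Section XI.9]{DS}: if $S$ belongs to the Schatten class of integer exponent $p$, then the regularised determinant $\det_p(1+\lambda S)$ and the operator $\det_p(1+\lambda S)(1+\lambda S)^{-1}$ are entire functions of $\lambda$ bounded by $C\exp(C|\lambda|^p)$. We set
$$g(z)=e^{-z^8}\,{\det}_7\big(1+(z-\kappa)S\big).$$
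Then $g\in\mathcal E$ and $g(\kappa)\ne0$. On $\overline V$ we have $(z-Z)^{-1}=S(1+(z-\kappa)S)^{-1}$, so $g(z)(z-Z)^{-1}$ is entire and decays rapidly in vertical strips. The kernel of $g$ is $\frac1{2\pi i}\int g(z)e^{-zt}dz$, where the integral is taken upwards along any vertical line. Using $\re z=\kappa$ for $t>0$ and $\re z=-\kappa$ for $t<0$, we find on $\overline V$
$$g(Z)=\frac1{2\pi i}\left(\int_{\re z=\kappa}-\int_{\re z=-\kappa}\right)g(z)(z-Z)^{-1}dz,$$
which vanishes by Cauchy's theorem.
\end{proof}

\section{Recurrence of positive vectors}\label{sec: recurrence}
Here we prove the following statement about an almost negative form $Q$.

\begin{thm}\label{thm: recurrence}
If $x\in D$ and $Q(x)>0$, then there is $c>0$ such that
$$\int_{-T}^T|Q(U_tx,x)|\,dt\ge cT$$
for all sufficiently large $T$.
\end{thm}

We fix $x\in D$, on which the constants may now depend. For $\re z>0$ and $z\notin\Sigma_+$ we write
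$$y_z=(z-Z)^{-1}x,\qquad F(z)=Q(y_z,x).$$
The function $F$ is meromorphic and $|F(z)|\le C\|y_z\|$. Since $Zy_z=zy_z-x$, Equation \eqref{eq: skew} gives
\begin{equation}\label{eq: Pick}
(z+\bar w)\,Q(y_z,y_w)=F(z)+\overline{F(w)}.
\end{equation}
For $\re z>\omega$ we have $F(z)=\int_0^\infty e^{-zt}Q(U_tx,x)\,dt$, so $F$ is bounded on the line $\re z=\kappa$. Given $g\in\mathcal E$ with kernel $\rho$, we put $g^\sharp(z)=\overline{g(-\bar z)}$. The kernel of $gg^\sharp$ is $k(t)=\int\rho(s+t)\overline{\rho(s)}\,ds$. Since $k(t)Q(U_tx,x)$ is conjugated when $t$ changes sign,
\begin{equation}\label{eq: Parseval}
Q(g(Z)x)=\int_\R k(t)\,Q(U_tx,x)\,dt=\frac1\pi\re\int_\R(gg^\sharp F)(\kappa+i\xi)\,d\xi.
\end{equation}
We want to move the last integral to the imaginary axis. The next two lemmas control the sign and the size of $F$ there.

\begin{lemma}\label{lemma: sign}
If $\xi\in\R$ and $i\xi\notin\Sigma_0$, then $\re F(z)\le C\re z$ for all $z$ near $i\xi$ with $\re z>0$.
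\end{lemma}
\begin{proof}
The poles do not accumulate at $i\xi$ by Lemma \ref{lemma: spectrum}. By \eqref{eq: Pick} we have $\re F(z)=(\re z)\,Q(y_z)$. If the lemma is false, there are $z_n\to i\xi$ with $Q(y_{z_n})\to+\infty$. Since $\|y_{z_n}\|_D\le C(\|y_{z_n}\|+1)$, this implies $\|y_{z_n}\|\to\infty$. The vectors $v_n=y_{z_n}/\|y_{z_n}\|$ are bounded in $D$ and satisfy $(z_n-Z)v_n\to0$. After passing to a subsequence they converge weakly in $D$ to a vector $v$ with $Zv=i\xi v$, and $Bv_n\to Bv$ in norm.

We have $Q(v_n)\ge0$ for large $n$. By \eqref{eq: Garding} the norms $\|Bv_n\|$ are then bounded away from zero, so $v\ne0$. By (A2) and the weak lower semicontinuity of the norm, $Q(v)\ge\limsup Q(v_n)\ge0$. Hence $i\xi\in\Sigma_0$, which is a contradiction.
\end{proof}

\begin{lemma}\label{lemma: size}
There are a constant $K_0$ and integers $\nu(K)=O(K^6)$ such that the following holds for $K\ge K_0$. Every point $z$ with $0<\re z\le\kappa$ and $|\im z|\le K$ is the centre of a circle of radius less than $\frac12\re z$ which avoids $\Sigma_+$ and on which
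$$|F|\le(K/\re z)^{\nu(K)}.$$
\end{lemma}
\begin{proof}
We set
$$n=\lfloor C_0(2K)^6\rfloor+1,\qquad\delta=\frac{\re z}{10n},\qquad\gamma=\frac{\delta}{(2K+\kappa)^2}.$$
For large $K$ we have $\gamma\le K^{-2}$. We call a point $w\notin\Sigma_+$ \emph{bad} if $\re w\ge\delta$, $|w|\le2K$ and $\|y_w\|\ge\gamma^{-3n}$. We claim that, if $K_0$ is large enough, there are no $n$ bad points at mutual distances at least $\delta$.

Suppose that $w_1,\dots,w_n$ are such points and write $y_j=y_{w_j}$. The operator $S=(-\kappa-Z)^{-1}$ has norm at most one. The numbers $s_j=-1/(w_j+\kappa)$ satisfy $|s_j|\le1$ and $|s_j-s_k|\ge\gamma$ for $j\ne k$. The resolvent identity gives $(S-s_j)y_j=-s_jSx$, and therefore the polynomials $p_j(s)=\prod_{k\ne j}(s-s_k)$ satisfy
$$\|p_j(S)\|\le2^n,\qquad\|p_j(S)y_k-p_j(s_k)y_k\|\le n2^n\|x\|.$$
Let $y=\sum a_ky_k$ and $A=\max_k|a_k|\|y_k\|$, so that $\sum|a_k|\le n\gamma^{3n}A$. Applying $p_j(S)$ to $y$, for an index $j$ where the maximum is attained, we obtain
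$$\gamma^nA\le2^n\|y\|+n^22^n\gamma^{3n}\|x\|A.$$
For large $K$ this gives $A\le2(2/\gamma)^n\|y\|$. In particular the vectors $y_j$ are linearly independent. Let $M$ be the endomorphism of their span defined by $My_j=w_jy_j$. Then
$$\|Zy-My\|=\Big|\sum a_k\Big|\,\|x\|\le2n(2\gamma^2)^n\|x\|\|y\|.$$
By \eqref{eq: Pick} and $|F(w_j)|\le C\|y_j\|$ we also have
$$|Q(y)|\le\frac C\delta\sum_{j,k}|a_j||a_k|\big(\|y_j\|+\|y_k\|\big)\le\frac{Cn^2\gamma^{3n}A^2}{\delta}\le Cn^24^n\gamma^{n-1}\|y\|^2.$$
For large $K$ the hypotheses of Lemma \ref{lemma: dimension}(2) are therefore satisfied, and $n\le C_0(2K)^6$. This contradiction proves the claim.

It follows that the bad points are covered by fewer than $n$ discs of radius $\delta$. The sum of their diameters is less than $\frac15\re z$, so there is a circle with centre $z$ and radius less than $\frac12\re z$ which avoids both these discs and $\Sigma_+$. Its points satisfy $\re w\ge\delta$ and $|w|\le2K$, so $|F|\le C\gamma^{-3n}$ on it. For large $K$ we have $\gamma^{-1}\le(K/\re z)^{10}$, and we can take $\nu(K)=31n$.
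\end{proof}

\begin{prop}\label{prop: definitisation}
There is a finite or infinite sequence $z_1,z_2,\dots$ in $\{\re z\ge0\}$, with $\#\{j:|z_j|\le K\}=O(K^{12})$, such that
$$Q(g(Z)x)\le0$$
for every $g\in\mathcal E$ which vanishes on this sequence, repetitions being understood as multiplicities.
\end{prop}
\begin{proof}
We list each pole of the resolvent in $\{\re z>0\}$ as many times as its order, and each point $i\xi\in\Sigma_0$ exactly $\nu(K_0+|\xi|)+2$ times. The counting estimate follows from Lemma \ref{lemma: spectrum}.

We will use the following fact \cite[Theorem 3.1.11]{Hormander}: if a function $f$ is holomorphic on the right of an open interval of the imaginary axis and is $O((\re z)^{-\nu})$ there, then as $\epsilon\to0^+$ the functions $\xi\mapsto f(\epsilon+i\xi)$ converge on that interval to a distribution of order at most $\nu+1$, and the convergence holds against compactly supported test functions of class $C^{\nu+1}$.

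The poles of $F$ do not accumulate at any point of the imaginary axis. By Lemma \ref{lemma: size} and the maximum principle, $F$ has a boundary value, whose order on $(-K,K)$ is at most $\nu(K)+1$. Let $u$ be its real part. By Lemma \ref{lemma: sign}, $u\le0$ away from the points corresponding to $\Sigma_0$.

Let $g$ be as in the statement and $G=gg^\sharp F$. This function is holomorphic on $\{\re z>0\}$. By Lemma \ref{lemma: size} and the maximum principle,
\begin{equation}\label{eq: bound on G}
|G(z)|\le C(K/\re z)^{\nu(K)}\qquad\text{for }0<\re z\le\kappa,\ |\im z|\le K,
\end{equation}
with $C$ independent of $K\ge K_0$. The real part of the boundary value of $G$ is $|g(i\xi)|^2u$, and we claim that it is non-positive on all of $\R$. Indeed, let $\psi\ge0$ be a smooth test function. Near a point of $\Sigma_0$ the distribution $u$ has some finite order $r$, and by our choice of multiplicities $|g(i\xi)|^2\psi(\xi)$ vanishes at that point to order greater than $r$. Cutting off, we can approximate this function in $C^r$ by non-negative functions which vanish near the point. This proves the claim.

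For a large integer $K$ consider the polynomial
$$\psi_K(z)=\big(1-(z/K)^8\big)^{K^7}.$$
It has the following properties.
\begin{enumerate}
\item The function $\psi_K(i\xi)$ on $[-K,K]$, extended by zero, is non-negative and of class $C^{K^7-1}$.
\item $|\psi_K(r\pm iK)|\le(Cr/K)^{K^7}$ for $0\le r\le\kappa$.
\item $\psi_K\to1$ pointwise, and $|\psi_K(\kappa+i\xi)|\le C$ for $|\xi|\le K$.
\end{enumerate}
To check the last bound let $w=((\kappa+i\xi)/K)^8$. If $|\xi|\ge16\kappa$, then $|\arg w|\le\frac12$ and $|w|\le\frac32$, so $|1-w|\le1$. Otherwise $|w|\le CK^{-8}$.

We apply Cauchy's theorem to $G(z)\psi_K(z-\epsilon)$ on the rectangle $\epsilon\le\re z\le\kappa$, $|\im z|\le K$. Since $\nu(K)=O(K^6)$, property (2) and \eqref{eq: bound on G} show that the horizontal sides contribute $o(1)$ as $K\to\infty$, uniformly in $\epsilon$. By property (1) and the claim, $\re\int_{-K}^KG(\epsilon+i\xi)\psi_K(i\xi)\,d\xi$ has a non-positive limit as $\epsilon\to0$. Hence
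$$\re\int_{-K}^K(G\psi_K)(\kappa+i\xi)\,d\xi\le o(1).$$
We conclude by property (3), dominated convergence and \eqref{eq: Parseval}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: recurrence}]
Let $(z_j)$ be the sequence of Proposition \ref{prop: definitisation}, ordered by modulus. Adding the point $0$ if necessary, we may assume that it is not empty. We will construct a function vanishing on it as a product of two factors.

The first factor takes care of all but finitely many points. The kernels of the functions $e_L(z)=e^{-(z/L)^{16}}$ form an approximate identity as $L\to\infty$, so $e_L(Z)x\to x$ in $D$. We fix $L$ such that $Q(e_L(Z)x)>0$. For large $J$ let
$$g_1(z)=e_L(z)\prod_{j>J}\big(1-(z/z_j)^{13}\big).$$
The product is bounded by $\exp\big(|z|^{13}\sum_{j>J}|z_j|^{-13}\big)$, and the sum tends to zero as $J\to\infty$. Thus $g_1\in\mathcal E$. By \eqref{eq: Parseval} and dominated convergence we can fix $J$ so that $x_1=g_1(Z)x$ satisfies $Q(x_1)>0$. If the sequence is finite, we take $J$ to be its length.

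Let $I(T)=\int_{-T}^T|Q(U_tx,x)|\,dt$, and let $k$ be the kernel of $g_1g_1^\sharp$. Then
$$Q(U_tx_1,x_1)=\int_\R k(s)\,Q(U_{t+s}x,x)\,ds.$$
We split this integral at $|s|=T/2$. Since $|Q(U_tx,x)|\le Ce^{\omega|t|}$ and $k$ decays faster than every exponential, we obtain
\begin{equation}\label{eq: smoothing}
\int_{-T/2}^{T/2}|Q(U_tx_1,x_1)|\,dt\le C\big(I(T)+1\big).
\end{equation}

The second factor depends on $T$. Let $\tau=T/(2J)$, and for $j\le J$ let $w_j(t)=\tau^{-1}e^{-z_jt}$ on $[0,\tau]$ and $w_j(t)=0$ elsewhere. The function
$$g_2(z)=\prod_{j\le J}\Big(1-\int_\R w_j(t)e^{zt}dt\Big)$$
vanishes at $z_1,\dots,z_J$ and is bounded in vertical strips. It equals $1-\int w(t)e^{zt}dt$, where $w$ is a signed sum of convolutions of the $w_j$. Since $\re z_j\ge0$, we have $|w_j|\le1/\tau$. Hence $w$ is supported in $[0,T/2]$ and satisfies $|w|\le2^J/\tau$ and $\int|w|\le2^J$.

Proposition \ref{prop: definitisation} applies to $g_1g_2$, and together with \eqref{eq: smoothing} it gives
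$$0\ge Q\Big(x_1-\int_\R w(t)U_tx_1\,dt\Big)\ge Q(x_1)-\frac CT\big(I(T)+1\big).$$
The constant $C$ and the positive number $Q(x_1)$ do not depend on $T$, so the theorem follows.
\end{proof}

\section{The helicity of Legendrian fields}\label{sec: helicity}
In this section we associate an almost negative form to $(Y,\alpha)$. We choose a Riemannian metric with volume form $\alpha\wedge d\alpha$ for which $R$ has unit length and is orthogonal to $\ker\alpha$. Differential forms have complex coefficients, and their derivatives are taken in the sense of distributions.

Let $P=d^*\Delta^{-1}d$ be the orthogonal projection of the $L^2$ one-forms onto the coexact ones. It is a pseudodifferential operator of order zero, and its kernel consists of the closed forms. We define
$$H=\{A\in L^2(Y;T^*Y\otimes\C):PA=A,\ \alpha\wedge dA=0\},\qquad U_t=P\varphi_t^*.$$
The equation $\alpha\wedge dA=0$ says that the divergence-free vector field dual to $dA$ is tangent to $\ker\alpha$. Since $\varphi_t^*$ preserves $\alpha$ and the space of closed forms, $U_t$ is a strongly continuous group on the Hilbert space $H$. Moreover $\|U_t\|\le e^{\omega|t|}$ for some $\omega\ge 0$, by Gr\"onwall's inequality.

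Let $\mathcal D$ be the space of all $L^2$ one-forms $A$, not necessarily coexact, such that $\alpha\wedge dA=0$ and $L_RA\in L^2$. If $A\in D$, then $ZA=PL_RA$, and so $L_RA=ZA+[L_R,P]A$. The commutator has order zero because the principal symbol of $L_R$ is scalar. Thus $D\subset\mathcal D$ and
\begin{equation}\label{eq: Lie}
\|L_RA\|\le C\|A\|_D.
\end{equation}
For $A\in\mathcal D$ and $A'\in L^2$ we define
\begin{equation}\label{eq: Q}
Q(A,A')=\int_Y\alpha\wedge L_RA\wedge\overline{A'}-\int_YA(R)\,\overline{A'(R)}\,\alpha\wedge d\alpha.
\end{equation}
For smooth forms in $\mathcal D$ an integration by parts identifies $Q(A,A')$ with the helicity $\int_YA\wedge d\overline{A'}$, but we will only use the expression \eqref{eq: Q}.

\begin{lemma}\label{lemma: gauge}
The form $Q$ is Hermitian and $\varphi_t^*$-invariant on $\mathcal D$, and $Q(A,\theta)=0$ for every $A\in\mathcal D$ and every closed $\theta\in L^2$.
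\end{lemma}
\begin{proof}
The invariance is clear. For $A,A'\in\mathcal D$ the integral $\int\alpha\wedge\varphi_t^*A\wedge\varphi_t^*\overline{A'}$ does not depend on $t$. Differentiating it gives
$$\int_Y\alpha\wedge L_RA\wedge\overline{A'}=-\int_Y\alpha\wedge A\wedge L_R\overline{A'},$$
so $Q$ is Hermitian. For the last statement we may assume by density that $\theta$ is smooth. Let $f=\overline{\theta(R)}$, so that $L_R\overline\theta=df$. Since $\alpha\wedge dA=0$, we have $d(\alpha\wedge A)=A(R)\,\alpha\wedge d\alpha$. Therefore
$$\int_Y\alpha\wedge L_RA\wedge\overline\theta=-\int_Y\alpha\wedge A\wedge df=\int_YfA(R)\,\alpha\wedge d\alpha,$$
and the two terms of \eqref{eq: Q} cancel.
\end{proof}

\begin{prop}\label{prop: almost negative}
The restriction of $Q$ to $D\times H$ is almost negative.
\end{prop}
\begin{proof}
Condition (A1) follows from \eqref{eq: Lie} and Lemma \ref{lemma: gauge}, because $U_tA-\varphi_t^*A$ is closed.

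For $A\in D$ we write $A=a\alpha+\beta$ with $\beta(R)=0$. Then $\|A\|^2=\|a\|^2+\|\beta\|^2$ and $L_RA=(Ra)\alpha+L_R\beta$ with $(L_R\beta)(R)=0$. By \eqref{eq: Lie}, the $L^2$ norms of $Ra$ and $L_R\beta$ are bounded by $C\|A\|_D$. Equation \eqref{eq: Q} becomes
$$Q(A)=-\|A\|^2+\|\beta\|^2+\int_Y\alpha\wedge L_R\beta\wedge\overline\beta.$$
This is (A2) with $BA=\beta$ and $B'A=\beta+*(\alpha\wedge L_R\beta)$, both regarded as elements of $L^2$.

The equation $\alpha\wedge dA=0$ reads $\alpha\wedge d\beta=-a\,\alpha\wedge d\alpha$, and Cartan's formula gives $\iota_Rd\beta=L_R\beta$. Moreover $d^*A=0$, and $d^*(a\alpha)=-Ra$ because $R$ preserves the volume. Hence
$$d\beta=-a\,d\alpha+\alpha\wedge L_R\beta,\qquad d^*\beta=Ra.$$
By the ellipticity of $d+d^*$ we obtain $\|\beta\|_{H^1}\le C\|A\|_D$. Thus a subspace on which $\|A\|_D\le r\|\beta\|$ is mapped injectively by $B$ to a space of one-forms on which $\|\beta\|_{H^1}\le Cr\|\beta\|$. By Weyl's law for the Hodge Laplacian and the min-max principle, its dimension is at most $Cr^3$. This is (A3).
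\end{proof}

\section{Helicity and Reeb chords}\label{sec: chords}
In this section we assume that $N(T)$ is finite for every $T$. We construct vectors in $H$ by averaging the translates of $\Lambda$, and we compute $Q$ on them.

We first approximate $\Lambda$ by smooth forms. Composing the flows of finitely many contact vector fields which span $TY$, we obtain a family of contactomorphisms $\psi_u$, $u\in\R^m$, such that $\psi_0=\operatorname{id}$ and $u\mapsto\psi_u(y)$ is a submersion near $u=0$ for every $y\in Y$. Let $\Lambda_u=\psi_u(\Lambda)$, and let $\chi_\eta$ be a smooth probability density supported in $\{|u|<\eta\}$. For small $\eta$ there is a smooth two-form $\Omega_\eta$ such that
$$\int_Y\Omega_\eta\wedge\theta=\int\chi_\eta(u)\Big(\int_{\Lambda_u}\theta\Big)du$$
for all one-forms $\theta$. It is closed, and $\alpha\wedge\Omega_\eta=0$ because the links $\Lambda_u$ are Legendrian. The one-form $b_\eta=\iota_R\Omega_\eta$ therefore satisfies
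$$b_\eta(R)=0,\qquad\Omega_\eta=\alpha\wedge b_\eta,\qquad db_\eta=L_R\Omega_\eta,\qquad\alpha\wedge db_\eta=0.$$
For $\sigma\in C_c^\infty(\R)$ we define $b_\eta^\sigma=\int\sigma(t)\varphi_t^*b_\eta\,dt$, which is a smooth element of $\mathcal D$.

\begin{lemma}\label{lemma: vectors}
As $\eta\to0$, the forms $Pb_\eta^\sigma$ converge in $D$ to a vector $x_\sigma$. These vectors satisfy $U_sx_\sigma=x_{\sigma(\cdot-s)}$, and for every smooth one-form $\theta$
\begin{equation}\label{eq: x sigma}
\int_Yx_\sigma\wedge d\theta=-\int_\R\sigma'(t)\Big(\int_{\varphi_{-t}(\Lambda)}\theta\Big)dt.
\end{equation}
\end{lemma}
\begin{proof}
We have $db_\eta^\sigma=-\int\sigma'(t)\varphi_t^*\Omega_\eta\,dt$, and so
$$\int_Ydb_\eta^\sigma\wedge\theta=-\int\chi_\eta(u)\int_\R\sigma'(t)\Big(\int_{\varphi_{-t}(\Lambda_u)}\theta\Big)dt\,du.$$
The right hand side converges to that of \eqref{eq: x sigma}. It is an average of integrals over compact immersed surfaces, so by the trace theorem it is bounded by $C\|\theta\|_{H^{3/4}}$, uniformly in $\eta$. Hence $Pb_\eta^\sigma=d^*\Delta^{-1}db_\eta^\sigma$ is bounded in $H^{1/4}$ and converges as a distribution. By Rellich's theorem it converges in $L^2$, and the limit satisfies \eqref{eq: x sigma}. The convergence holds in $D$ because $ZPb_\eta^\sigma=-Pb_\eta^{\sigma'}$. Finally $\varphi_s^*b_\eta^\sigma=b_\eta^{\sigma(\cdot-s)}$, which gives the formula for $U_sx_\sigma$.
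\end{proof}

\begin{lemma}\label{lemma: chords}
There is a locally finite signed measure $\mu$ on $\R$ which vanishes near $0$, satisfies $|\mu|([-T,T])=2\Nalg(T)\le2N(T)$, and is such that
$$Q(x_\sigma,x_\tau)=\int_\R\rho\,d\mu,\qquad\text{where }\rho(t)=\int_\R\sigma'(s+t)\overline{\tau(s)}\,ds.$$
\end{lemma}
\begin{proof}
By Lemmas \ref{lemma: gauge} and \ref{lemma: vectors}, $Q(x_\sigma,x_\tau)$ is the limit of
$$Q(b_\eta^\sigma,b_\eta^\tau)=-\int_Y\alpha\wedge b_\eta^{\sigma'}\wedge\overline{b_\eta^\tau}=-\int_Y\alpha\wedge b_\eta^\rho\wedge b_\eta=\int_Y\Omega_\eta\wedge b_\eta^\rho.$$
We compute the limit of the last expression for an arbitrary $\rho\in C_c^\infty(\R)$. Note that it is an odd distribution in $\rho$, because $\int_Y\alpha\wedge\varphi_t^*b_\eta\wedge b_\eta$ is an odd function of $t$.

Let $\Phi_u\colon\R\times\Lambda\to Y$ be the map $\Phi_u(t,q)=\varphi_{-t}(\psi_u(q))$. For every two-form $\Theta$ we have
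$$\int_Yb_\eta^\rho\wedge\Theta=\int\chi_\eta(u)\Big(\int_{\R\times\Lambda}\rho(t)\,\Phi_u^*\Theta\Big)du.$$
In other words, up to a sign depending only on conventions, $b_\eta^\rho$ is obtained by integrating $\chi_\eta(u)\rho(t)\,du$ along the fibres of the submersion $(u,t,q)\mapsto\Phi_u(t,q)$. Integration along the fibres commutes with restriction to the curve $\Lambda_v$. Using Sard's theorem and the change of variables formula, we obtain
$$\int_Y\Omega_\eta\wedge b_\eta^\rho=\iint\chi_\eta(u)\chi_\eta(v)\,n_\rho(u,v)\,du\,dv.$$
Here $n_\rho(u,v)$ is the sum of $\pm\rho(t)$ over the intersection points $(t,q)$ of $\Phi_u$ with $\Lambda_v$, taken with their intersection signs. It is defined when these are transverse, which is the case for almost all $(u,v)$. It remains to find its limit as $(u,v)\to0$.

Choose $T$ which is not the length of a chord and such that $\rho$ is supported in $(-T,T)$. For $u=v=0$, the intersection points with $|t|\le T$ form the circles $\{0\}\times\Lambda$, together with two isolated points, at $t=\pm\ell$, for each chord of length $\ell<T$. For small $(u,v)$ all the relevant intersection points are close to these.

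Consider an isolated point $(t_0,q_0)$. Near its image we choose coordinates in which $\alpha=dz-p\,dx$ and $dx$ vanishes on neither of the tangent lines to $\Lambda$ and $\varphi_{-t_0}(\Lambda)$. The arcs of $\Lambda_v$ and $\varphi_{-t_0}(\Lambda_u)$ are then the one-jets of two functions $f_1$ and $f_2$ on an interval $[x_-,x_+]$. The nearby intersection points correspond to the critical points of $f=t_0+f_2-f_1$. The value of $t$ is the critical value, and the intersection sign is $\sgn f''$ up to an overall sign. When $f$ is Morse and $f'(x_\pm)\ne0$, integrating the derivative of $\sgn(f')\rho(f)$ gives
\begin{equation}\label{eq: Morse}
\sum_{f'(x)=0}\sgn f''(x)\,\rho(f(x))=\frac12\Big[\sgn(f')\rho(f)\Big]_{x_-}^{x_+}-\frac12\int_{x_-}^{x_+}|f'|\,\rho'(f)\,dx.
\end{equation}
The right hand side is continuous in $f$ for the $C^1$ topology. For $u=v=0$ the function $f$ has a single critical point, possibly degenerate, with value $t_0$. The same integration shows that the right hand side then equals
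$$\tfrac12\big(\sgn f'(x_+)-\sgn f'(x_-)\big)\rho(t_0).$$
Thus an isolated point contributes $0$ or $\pm\rho(t_0)$ to the limit.

A component of $\Lambda$ has a neighbourhood which is strictly contactomorphic to a neighbourhood of the zero section in $J^1S^1$. There \eqref{eq: Morse} holds on the circle with no boundary term, and $f\to0$ in $C^1$. Hence the circles $\{0\}\times\Lambda$ contribute nothing.

The limit is therefore $\int\rho\,d\mu$, where $\mu$ is an odd measure to which each chord of length $\ell$ contributes a mass $0$ or $\pm1$ at each of the points $\pm\ell$. If $\rho$ equals one near $-\ell$ and has small support, then $n_\rho(u,v)=\pm m(\ell)$ for small $(u,v)$. Thus $|\mu(\{\pm\ell\})|=|m(\ell)|$, and the lemma follows.
\end{proof}

\section{Proofs of the main results}\label{sec: proofs}
We now combine the results of the previous sections. What is still missing in order to apply Theorem \ref{thm: recurrence} is a positive vector.

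\begin{lemma}\label{lemma: positive}
If $N(T)$ is finite for every $T$, then there is $\sigma\in C_c^\infty(\R)$ with $Q(x_\sigma)>0$.
\end{lemma}
\begin{proof}
Suppose that $Q\le0$ on the invariant subspace $V=\{x_\sigma:\sigma\in C_c^\infty(\R)\}$. Since $\mu$ vanishes near $0$, we have $Q(x_\sigma)=0$ whenever $\sigma$ is supported in a sufficiently short interval. By the Cauchy--Schwarz inequality such a vector is $Q$-orthogonal to $V$. These vectors span $V$, by a partition of unity, so $Q$ vanishes on $V$.

By Lemma \ref{lemma: neutral} there is a non-zero $g\in\mathcal E$ such that $g(Z)V=0$. Let $\rho$ be its kernel, and choose $\sigma$ such that $h=(\rho*\sigma)'$ is not identically zero. By Lemma \ref{lemma: vectors}, the equation $g(Z)x_\sigma=0$ implies that
\begin{equation}\label{eq: relation}
\int_\R h(t)\Big(\int_{\varphi_{-t}(\Lambda)}\theta\Big)dt=0
\end{equation}
for all smooth one-forms $\theta$.

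Fix a one-form $\theta_0$. The length of $\varphi_{-t}(\Lambda)$ grows at most exponentially, while $h$ decays faster than every exponential. Hence
$$\lambda=h(t)\,dt\wedge(\varphi_{-t}^*\theta_0)|_\Lambda$$
defines a finite complex measure on $\R\times\Lambda$ with smooth density. Applying \eqref{eq: relation} to the products of $\theta_0$ with smooth functions, we see that the push-forward of $\lambda$ by $\Phi_0(t,q)=\varphi_{-t}(q)$ is zero.

Let $\Lambda^\circ\subset\Lambda$ be the complement of the countable set of endpoints of chords. If $\Phi_0(t,q)=\Phi_0(t',q')$ and $(t,q)\ne(t',q')$, then $q$ is an endpoint of a chord. Thus $\Phi_0^{-1}(\Phi_0(X))=X$ for every compact set $X\subset\R\times\Lambda^\circ$, and so $\lambda(X)=0$. Since $\R\times\Lambda^\circ$ has full Lebesgue measure, we conclude that $\lambda=0$. This holds for every $\theta_0$, which forces $h=0$. We have reached a contradiction.
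\end{proof}

\begin{proof}[Proof of Theorems \ref{thm: main} and \ref{thm: algebraic}]
We may assume that $N(T)$ is finite for every $T$. Let $\sigma$ be given by Lemma \ref{lemma: positive}, and let $\rho(t)=\int\sigma'(s+t)\overline{\sigma(s)}\,ds$, which is supported in some interval $[-T_0,T_0]$. By Lemmas \ref{lemma: vectors} and \ref{lemma: chords},
$$Q(U_tx_\sigma,x_\sigma)=\int_\R\rho(s-t)\,d\mu(s).$$
The form $Q$ is almost negative by Proposition \ref{prop: almost negative}, so Theorem \ref{thm: recurrence} gives $c'>0$ such that, for all large $T$,
$$c'T\le\int_{-T}^T|Q(U_tx_\sigma,x_\sigma)|\,dt\le2\|\rho\|_{L^1}\Nalg(T+T_0).$$
Since $\Nalg\le N$ by Lemma \ref{lemma: chords}, both theorems follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: main}]
A chord which does not lie on a closed orbit is an embedded arc oriented by $R$, and so it is determined by its image. The first statement therefore follows from Theorem \ref{thm: main}. If $\Lambda$ is null-homologous, then $\operatorname{lk}(\Lambda,\varphi_t(\Lambda))$ is defined and locally constant for $t>0$ away from the lengths of the chords, and it jumps by $\pm m(\ell)$ at $t=\ell$. The second statement therefore follows from Theorem \ref{thm: algebraic}.
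\end{proof}

\begin{thebibliography}{99}
\bibitem{Alves} M.~R.~R. Alves, \emph{Legendrian contact homology and topological entropy}, arXiv:1410.3381.
\bibitem{ACH} M.~R.~R. Alves, V.~Colin and K.~Honda, \emph{Topological entropy for Reeb vector fields in dimension three via open book decompositions}, arXiv:1705.08134.
\bibitem{Arnold} V.~I. Arnold, \emph{First steps in symplectic topology}, Russian Math. Surveys \textbf{41} (1986), no.~6, 1--21.
\bibitem{AK} V.~I. Arnold and B.~A. Khesin, \emph{Topological methods in hydrodynamics}, Springer, 1998.
\bibitem{BC} F.~Bro\'ci\'c and D.~Cant, \emph{Lengths of Reeb chords and Viterbo restriction}, arXiv:2606.16270.
\bibitem{CHR} V.~Colin, U.~Hryniewicz and A.~Rechtman, \emph{Homoclinic orbits, Reeb chords and nice Birkhoff sections for Reeb flows in 3D}, arXiv:2501.11725.
\bibitem{DR} N.~V. Dang and G.~Rivi\`ere, \emph{Poincar\'e series and linking of Legendrian knots}, arXiv:2005.13235.
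\bibitem{DS} N.~Dunford and J.~T. Schwartz, \emph{Linear operators. Part II}, Interscience, 1963.
\bibitem{EN} K.-J. Engel and R.~Nagel, \emph{One-parameter semigroups for linear evolution equations}, Springer, 2000.
\bibitem{Hormander} L.~H\"ormander, \emph{The analysis of linear partial differential operators I}, second edition, Springer, 1990.
\bibitem{HT1} M.~Hutchings and C.~H. Taubes, \emph{Proof of the Arnold chord conjecture in three dimensions I}, Math. Res. Lett. \textbf{18} (2011), 295--313.
\bibitem{HT2} M.~Hutchings and C.~H. Taubes, \emph{Proof of the Arnold chord conjecture in three dimensions II}, Geom. Topol. \textbf{17} (2013), 2601--2688.
\bibitem{Kato} T.~Kato, \emph{Perturbation theory for linear operators}, second edition, Springer, 1976.
\bibitem{LMM} P.~Lancaster, A.~S. Markus and V.~I. Matsaev, \emph{Definitizable operators and quasihyperbolic operator polynomials}, J. Funct. Anal. \textbf{131} (1995), 1--28.
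\bibitem{Langer} H.~Langer, \emph{Spectral functions of definitizable operators in Krein spaces}, Lecture Notes in Math. \textbf{948}, Springer, 1982, 1--46.
\bibitem{Mohnke} K.~Mohnke, \emph{Holomorphic disks and the chord conjecture}, Ann. of Math. \textbf{154} (2001), 219--222.
\bibitem{Pontryagin} L.~S. Pontryagin, \emph{Hermitian operators in spaces with indefinite metric}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{8} (1944), 243--280.
\bibitem{Rumin} M.~Rumin, \emph{Formes diff\'erentielles sur les vari\'et\'es de contact}, J. Differential Geom. \textbf{39} (1994), 281--330.
\bibitem{Shelukhin} E.~Shelukhin, \emph{On orderability and the chord conjecture}, arXiv:2608.10493.
\end{thebibliography}

\end{document}
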